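\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\sO}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
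\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\uA}{\underline A}
\newcommand{\lf}[1]{\langle #1\rangle}

\begin{document}

\title[Gluing for stable pairs of any dimension]{Gluing for stable pairs of any dimension in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\textsc{Abstract.} We prove Koll\'ar's gluing theorem for stable pairs of arbitrary dimension over a field of positive characteristic, and over an excellent Dedekind domain with positive residue characteristics. Nothing else is assumed about the residue fields, and nothing about the singularities of the fibers. Outside characteristic zero, the proof uses no Minimal Model Program and no resolution of singularities beyond dimension two.

\bigskip
\noindent\emph{Keywords and MS classification: Stable pairs, semi-log canonical singularities, log canonical centers, mixed and positive characteristic. 14B05, 14E30, 14G17, 14G45, 14J10.}
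\end{quote}

\tableofcontents

\section{Introduction}

Stable pairs have semi-log canonical (slc) singularities, and are often not normal. Birational geometry applies to their normalizations, so most constructions of stable pairs, such as that of stable limits, end by gluing log canonical (lc) pairs along their boundaries. Over a field of characteristic zero, Koll\'ar proved that this last step always succeeds \cite[Theorem 5.13]{Kol13}.

Posva extended this result to low dimensions in other characteristics. In \cite{Pos24} he treated surfaces over any field, and threefolds over perfect fields of characteristic $>5$. In \cite[Theorem 1]{Pos21} he treated threefolds that are flat over a DVR of mixed characteristic with uniformizer $\pi$, assuming that $(X,\Delta+X_\pi)$ is slc. He also obtained the case of fourfolds when, in addition, the residue field is perfect of characteristic $>5$ and the special fiber of the normalization is $S_2$ along the conductor \cite[\S3.1]{Pos21}. In higher dimension this method would need resolutions, the Minimal Model Program, and the finiteness of pluricanonical representations. The last of these was recently proved for surfaces in characteristic $>42$ by Qin \cite{Qin}. For recent announcements on resolution over perfect fields, which we do not use, see \cite{JS}.

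We prove the gluing theorem without these restrictions. Let $(\bar X,\bar D+\bar\Delta)$ be an lc pair over a ring $R$, where $\bar D$ is reduced with normalization $\bar D^n$. A \emph{gluing datum} is a finite surjective $R$-morphism from $\bar D^n$ to a normal scheme, of degree two over every generic point, whose covering involution $\tau$ preserves $\Diff_{\bar D^n}\bar\Delta$. Here $\tau$ is defined on the components where the morphism is separable. If no generic point of $\bar D$ has characteristic $2$, this is the same as a generically fixed point free $R$-involution of $(\bar D^n,\Diff_{\bar D^n}\bar\Delta)$.

\begin{theoremintro}[see Propositions \ref{prop:quotient} and \ref{prop:descent}]\label{thm:main}
Let $R$ be a field of positive characteristic, or an excellent Dedekind domain whose maximal ideals have positive residue characteristic. In every dimension, normalization induces a bijection on isomorphism classes
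\[
\begin{pmatrix}
\text{Slc pairs }(X,\Delta)\\
\text{proper over }R\\
\text{with }K_X+\Delta\text{ ample}
\end{pmatrix}
\overset{1:1}{\longrightarrow}
\begin{pmatrix}
\text{Lc pairs }(\bar X,\bar D+\bar\Delta)\text{ proper over }R\\
\text{with }K_{\bar X}+\bar D+\bar\Delta\text{ ample,}\\
\text{together with a gluing datum}
\end{pmatrix}.
\]
\end{theoremintro}

For instance $R$ can be $\bZ$, and the fibers may be non-reduced or contain lc centers. Flatness over a DVR can be read on the normalization, and so can the slc property of $(X,\Delta+X_\pi)$. So the following is a special case. In dimension three and mixed characteristic it is \cite[Theorem 1]{Pos21}.

\begin{theoremintro}
Let $R$ be an excellent DVR of mixed or equal characteristic, with uniformizer $\pi$ and residue characteristic $p>0$. In every dimension, the bijection of Theorem \ref{thm:main} matches the flat pairs for which $(X,\Delta+X_\pi)$ is slc with the flat pairs for which $(\bar X,\bar D+\bar\Delta+\bar X_\pi)$ is lc.
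\end{theoremintro}

We do not treat bases of dimension $\geq2$, nor the question, also studied in \cite{Pos21}, of whether gluing commutes with taking fibers.

The outline of the proof is Koll\'ar's: one attaches a source to each lc center, and bounds the gluing relation by the automorphisms of the sources. As in \cite{Pos21}, a theorem of Witaszek then gives the quotient. Two inputs need new proofs. The first says that two lc places whose centers meet become transversal divisors on a model of $\bar X\times\mathbb G_m^2$ (Theorem \ref{thm:link}). It replaces $\mathbb P^1$-links, and it applies to horizontal as well as vertical centers. The second says that automorphisms of sources act on pluricanonical forms by roots of unity (Proposition \ref{prop:torsion}).

Both come from the Rees algebra of two valuations. These algebras, and the geodesics they define, are familiar in K-stability \cite{XZ21,ABB}. Our second use of them is inspired by the Harder--Narasimhan filtrations of \cite{XZ20} and the weight functions of \cite{MN}. Here the algebras are not known to be finitely generated. We find divisors on them through a Shilov boundary, which requires log discrepancies of arbitrary real valuations. Our treatment of these is related to \cite{Tem,Can}, and uses the minimal pairs of \cite{APZ}. Stable forms and their lifting from divisors come from \cite{BST,BMP}.

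\section{Preliminaries}

\subsection{Conventions and notations}
For pairs, nodes, demi-normal schemes and the different we follow \cite{Kol13,Pos21}. Pairs are equidimensional. An \emph{lc point} of an lc pair is a generic point of the scheme, or the generic point of the center of a divisor of discrepancy $-1$. Its closure is an \emph{lc center}. Being an lc point is \'etale-local.

\begin{notation}
Up to the end of Section \ref{sec:sources}, $V$ is a field of characteristic $p>0$ or a complete DVR of residue characteristic $p$. Its fraction field is $k$ and its residue field is $\kappa$. We let $\pi$ be a uniformizer, with $\pi=1$ if $V$ is a field. Canonical sheaves are defined using the dualizing module $\pi V\subset k$.

A \emph{function field} $K$ is a finitely generated extension of $k$. A \emph{model} is an integral separated $V$-scheme of finite type with function field $K$. Alterations are normal and projective. Valuations are real and non-negative on $V$. A valuation is \emph{divisorial} if it is trivial or a positive multiple of $\ord_E$, for a prime divisor $E$ on a normal model. The \emph{Gauss extension} of $v$ to $K(z)$ with weight $\alpha$ is $\sum c_iz^i\mapsto\min_i(v(c_i)+i\alpha)$, and similarly in several variables.
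\end{notation}

Besides resolution of excellent surfaces \cite{Lip}, we use the following results.
\begin{itemize}
\item[(R1)] If $B$ is a regular domain of finite type over $V$ and $Y\to\Spec B$ is an alteration, the trace $H^0(Y,\omega_Y)\to\omega_B$ is surjective. This is dual to the derived direct summand theorem \cite[Theorem 1.2]{Bha}.
\item[(R2)] Let $(B,\fm)$ be an excellent local domain of residue characteristic $p$, and $Y\to\Spec B$ an alteration. For $i<\dim B$, every class in $H^i_\fm(Y,\sO_Y):=H^iR\Gamma_\fm R\Gamma(Y,\sO_Y)$ dies on a finite cover of $Y$ \cite[Corollary 3.7]{BMP}.
\item[(R3)] Let $L$ be a henselian valued field of rank one and residue characteristic $p$, algebraic over $\bar k(f_1^{1/p^\infty},\dots,f_n^{1/p^\infty})$. Its completion is perfectoid. Hence every finite extension of $L$ is separable and contains, for each $\epsilon>0$, an element of trace $1$ and value $\geq-\epsilon$ \cite[3.7, 5.23, 6.7]{Sch}, \cite[\S6.6]{GR}.
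\item[(R4)] If $v,v'$ are divisorial valuations centered at the maximal ideal of a normal excellent local domain, then $v\leq Cv'$ on that ring for some $C$ (Izumi--Rees, see \cite{HS}).
\item[(R5)] Let $X$ be separated of finite type over an excellent scheme. The geometric quotient of $X$ by a finite set theoretic equivalence relation exists, as an algebraic space of finite type, provided that of $X_\bQ$ does \cite[Theorem 1.4]{Wit}, \cite[Theorem 6]{Kol12}.
\item[(R6)] Over a field of characteristic zero, Theorem \ref{thm:main} holds, intersections of lc centers are unions of lc centers, and a point of $\bar D^n$ is an lc point if and only if its image in $\bar X$ is one \cite[5.13 and \S4.4]{Kol13}.
\end{itemize}

\subsection{Forms and residues}
Let $\omega_K$ be the generic stalk of the canonical sheaf of a model of $K$. An \emph{$r$-form} is a non-zero $\Omega\in\omega_K^{\otimes r}$. The letters $\eta,\theta$ denote elements of $\omega_K$. We put
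\[
A_\Omega(c\ord_E)=c\left(1+\tfrac1r\ord_E\Omega\right),\qquad
\Omega\lf{z_1,\dots,z_j}=\Omega\otimes(\dlog z_1\wedge\dots\wedge\dlog z_j)^{\otimes r},
\]
where the $z_i$ are new variables. Thus
\begin{equation}\label{eq:scale}
A_{f\Omega}(v)=A_\Omega(v)+v(f)/r .
\end{equation}
For a finite extension $K'/K$ we have $\omega_{K'}=\operatorname{Hom}_K(K',\omega_K)$, and the trace $\Tr$ is evaluation at $1$. The field trace is written $\tr$. We use three standard facts about divisorial valuations.
\begin{itemize}
\item[(F1)] $A_{\Tr\theta}(v)\geq\min_{v'|v}A_\theta(v')$, and likewise after henselization. Indeed, for an extension of DVRs with ramification index $e$, the trace maps $\fm'^j\omega'$ into $\fm^{\lfloor j/e\rfloor}\omega$.
\item[(F2)] If $K'/K$ is finite separable and $v'|v$, then $A_\Omega(v')\geq A_\Omega(v)$.
\item[(F3)] A divisorial valuation $v$ of $K(z)$ has divisorial restriction to $K$, and $A_{\Omega\lf z}(v)\geq A_\Omega(v|_K)$. Equality holds for Gauss extensions.
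\end{itemize}
We say that $\Omega$ is \emph{lc} if $A_\Omega\geq0$ on all divisorial valuations. An \emph{lc place} is a divisor $E$ with $A_\Omega(\ord_E)=0$. It has a residue $\Omega_E$, which is an $r$-form on $k(E)$. If $E$ is vertical, the ground ring for $k(E)$ is $\kappa$. When we take residues we assume $r$ even, so that signs play no role.

\begin{lemma}\label{lem:residue}
Let $E$ be an lc place of an lc form $\Omega$. Then $\Omega_E$ is lc. Let $\Gamma$ be an lc place of $\Omega_E$ with residue $\Omega_\Gamma$, centered at a point $x$ of a model of $K$. Then $\Omega$ has an lc place centered at $x$ with residue $(k(\Gamma)(z),\Omega_\Gamma\lf z)$.
\end{lemma}
\begin{proof}
Any divisor $\Gamma$ of $k(E)$ is a codimension two point, lying on $E$, of a high enough model. After resolving this two-dimensional germ, it has regular parameters $e,f$ such that $E=\{e=0\}$ and the divisor of $\Omega$ is supported on $\{ef=0\}$. The order of $\Omega_E$ along $\Gamma$ is the order of $\Omega$ along $\{f=0\}$, so it is $\geq-r$. In case of equality, blow up the point.
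\end{proof}

\subsection{Stable forms and effective rings}
All $V$-subalgebras of $K$ are assumed to have fraction field $K$. If $B$ is a finitely generated one, put
\[
T(B)=\bigcap_Y\Tr H^0(Y,\omega_Y)\subset\omega_K ,
\]
where $Y$ runs through the alterations of $\Spec B$. This module increases with $B$, and does not change under finite extensions of $B$ inside $K$. Its elements are regular along every divisor centered on $\Spec B$. For an arbitrary subalgebra $\sA$ we let $T(\sA)=\bigcup_{B\subset\sA}T(B)$. We need one more result.
\begin{itemize}
\item[(R7)] If $V$ is a finitely generated field, $T(B)$ is the parameter test module. It is computed by a single alteration, and commutes with localization \cite[\S3]{BST}.
\end{itemize}

Let $K'$ be algebraic over $K$. A \emph{symbol} on $K'$ is a form
\[
\sigma=\lambda\otimes\dlog f_1\wedge\dots\wedge\dlog f_n\in\operatorname{Hom}_k(k',k)\otimes_{k'}\Omega^n_{K'/k'}=\omega_{K'} .
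\]
Here $k'\subset K'$ is finite over $k$, the $f_i$ are a separating transcendence basis of $K'/k'$, and $\lambda\neq0$ does not decrease $\pi$-adic orders (an empty condition if $V$ is a field). Some finite extension of $K$ carries a symbol. By the Hahn--Banach theorem, $\lambda$ extends to any finite extension of $k'$ with the same property.

\begin{lemma}\label{lem:symbol}
Let $\sA\subset K$ be a subalgebra and $\sigma$ a symbol on a finite extension $K'$ of $K$. There is $H\in K'^\times$, integral over $\sA$, such that $\Tr(g\sigma)\in T(\sA)$ whenever $g^N/H$ is integral over $\sA$ for some $N\geq1$. If the $f_i$ are integral over $\sA$, one can take $H=\pi f_1\cdots f_n$.
\end{lemma}
\begin{proof}
Writing the $f_i$ as quotients of integral elements, we reduce to the last assertion. We may increase $N$ so that it is prime to $p$, and assume that $\sA=B$ is finitely generated. The $K'$-algebra obtained by adjoining $z_0=\pi^{1/N}$ and $z_i=f_i^{1/N}$ is \'etale of degree prime to $p$. So it suffices to treat the trace of $g\sigma$ from each of its factors $K''$.

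Let $V''$ be the normalization of $V$ in $k''=k'(z_0)$, and $B_0=V''[z_1,\dots,z_n]$. On $K''$ we have $g\sigma=g'\eta_0$, where $g'$ is integral over $B$ and
\[
\eta_0=z_0(\lambda\circ\tr_{k''/k'})\otimes dz_1\wedge\dots\wedge dz_n\in\omega_{B_0}.
\]
Let $Y$ be an alteration of $\Spec B$. Take a finite normal extension $M$ of $\Frac B_0$ containing a compositum of $K''$ and $k(Y)$. The normalization $Y_1$ of $Y$ in $M$ maps to $\Spec B_0$. Choose an alteration $Y_2$ of $\Spec B_0$ with function field $M$ that dominates a compactification of $Y_1$, and on which $\operatorname{Aut}(M/\Frac B_0)$ acts.

By (R1) there is $\theta\in H^0(Y_2,\omega_{Y_2})$ such that, as a linear map on $M$, $\theta(1)=\eta_0$. Extend each embedding of $K''$ in $M$ over $\Frac B_0$ to an automorphism $\iota$ of $M$. Then $\theta'=\sum_\iota\theta\circ\iota$ is regular on $Y_1$. Its restriction to $K''$ is $\tr(\cdot)\eta_0$, which means that $\Tr_{M/K''}\theta'$ is the pullback of $\eta_0$. Hence $\Tr_{M/k(Y)}(g'\theta')$ is a regular form on $Y$ with trace $\Tr_{K''/K}(g\sigma)$.
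\end{proof}

In particular $T(B)\neq0$. The next definition extends to non-Noetherian rings the condition that $\Omega$ has no zeros, that is, that the boundary defined by $\Omega$ is effective.

\begin{definition}
Let $\Omega$ be an $r$-form. The pair $(\sA,\Omega)$ is \emph{effective} if $\eta_1\cdots\eta_r/\Omega\in\sA$ for all $\eta_1,\dots,\eta_r\in T(\sA)$.
\end{definition}

The local ring of a divisor $E$ with $\ord_E\Omega\leq0$ is effective. Effectivity is preserved by intersections of rings, by integral extensions inside $K$, and by replacing $\Omega$ with a unit times a power of $\Omega$. Using the alterations $Y\times\mathbb G_m$, we see that it passes to $(\sA[z^{\pm1}],\Omega\lf z)$. If $V$ is a finitely generated field, (R7) shows that it is preserved by localization, and does not depend on the choice of a finitely generated ground field inside $\sA$.

\begin{proposition}\label{prop:adjunction}
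Let $\sB\subset K$ be a subalgebra and $e\in\sB$ a prime element. Assume that $\sB_{(e)}$ is the local ring of a divisor $E$ with $\ord_E\Omega=0$, and that one of the following holds:
\begin{enumerate}
\item $\sB$ is an intersection of local rings of divisors along which $\ord\Omega\leq0$, all but finitely many of which lie on one model;
\item $V$ is a finitely generated field and $(\sB,\Omega)$ is effective.
\end{enumerate}
Then $(\sB/e,(\Omega/e^r)_E)$ is effective.
\end{proposition}
\begin{proof}
Let $B\subset\sB$ be finitely generated, containing $e$, and large enough that $\sB_{(e)}$ is a localization of $B$. Let $\bar B$ be its image in $\sB/e$. There is an alteration $Y$ of $\Spec B$ such that products of $r$ elements of $\Tr H^0(Y,\omega_Y)$ lie in $\sB\Omega$. In case (a), take a birational model on which all the given divisors appear. In case (b), use (R7). Let $E'\subset Y$ be a divisor over $E$.

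We claim that every $\eta\in T(\bar B)$ lies in the image of
\[
H^0(Y,\omega_Y(E'))\to H^0(E',\omega_{E'})\to\omega_{\bar B}.
\]
We check this at each maximal ideal $\fm$ of $\bar B$. In residue characteristic zero it follows from Grauert--Riemenschneider vanishing on a log resolution of $(Y,E')$. Otherwise let $d=\dim B_\fm$. By local duality, we must show that the functional $\eta$ vanishes on the kernel of
\[
H^{d-1}_\fm(\bar B)\to H^{d-1}_\fm(E',\sO_{E'})\to H^d_\fm(Y,\sO_Y(-E')).
\]
The image on $E'$ of a class in this kernel comes from $H^{d-1}_\fm(Y,\sO_Y)$. By (R2) it dies on a finite cover of $E'$. Since $\eta$ is a trace from this cover, the claim follows.

Now lift $\eta_1,\dots,\eta_r\in T(\bar B)$ to $\theta_i\in H^0(Y,\omega_Y(E'))$. Then $\prod_i\Tr(e\theta_i)/\Omega$ belongs to $\sB$. Residues commute with traces, so its class modulo $e$ is $\eta_1\cdots\eta_r/(\Omega/e^r)_E$.
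\end{proof}

\section{Log discrepancies of real valuations}

\subsection{Approximation by divisors}

\begin{notation}
Let $w$ be a valuation of a function field $K$, with $w(\pi)>0$ if $V$ is a DVR. Let $K^h$ be the henselization. The valuations of $K$ that agree with $w$ on $k$ are given the topology of pointwise convergence. For $0\neq\eta\in\omega_K$ we put
\begin{align*}
\uA_\eta(w)&=\sup_{W\ni w\text{ open}}\ \inf\{A_\eta(v): v\in W\text{ divisorial}\},\\
a_\eta(w)&=\sup\{w(g):\eta=\Tr_{K'/K^h}(g\sigma)\},
\end{align*}
where $K'/K^h$ is finite, $g\in K'$, and $\sigma$ is a symbol on $K'$. Both satisfy \eqref{eq:scale}. We extend them to $r$-forms by that rule, giving $\eta^r$ the same value as $\eta$.
\end{notation}

The function $\uA_\eta$ is lower semicontinuous, and it is never $-\infty$. Indeed, cover a proper model by finitely many $\Spec B_i$ and pick $0\neq\eta_i\in T(B_i)$. Then $A_\eta(v)\geq\min_iv(\eta/\eta_i)$ for every divisorial $v$.

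If $K'/K$ is finite, $K'\otimes_KK^h$ is the product of the henselizations of $K'$ at the extensions of $w$, and $\Tr_{K'/K}$ is the sum of the local traces. Approximating coordinates in a basis of $K'/K$, we can replace an element of one factor by an element of $K'$ that has the same value at that place, arbitrarily large values at the others, and nearly the same trace. We call this \emph{weak approximation}. It does not require separability.

\begin{lemma}\label{lem:lift}
Let $\sigma$ be a symbol on a finite extension $K'$ of $K^h$, let $K''/K'$ be finite, and let $\epsilon>0$. Then $\sigma=\Tr(g\sigma')$ for a symbol $\sigma'$ on a finite extension of $K''$ and some $g$ with $w(g)\geq-\epsilon$.
\end{lemma}
\begin{proof}
Let $q$ be a power of $p$, and $k_1/k'$ a finite normal extension containing the $q$-th roots of unity. Extend $\lambda$ to $\lambda_1$ on $k_1$. The trace of $\lambda_1\otimes\bigwedge\dlog f_i^{1/q}$ from $k_1(f^{1/q})$ to $k'(f)$ is $\sigma$. Base-change to $K'$. One of the summands of this trace has the form $h\sigma$ with $w(h)\leq0$. So $\sigma=\Tr(h^{-1}\sigma_1)$ for a symbol $\sigma_1$ on $K_1=K'k_1(f^{1/q})$.

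Apply (R3) to the union of the fields $K_1$. Its conclusion is clear if $w$ is trivial, since that union is then perfect. For $q$ and $k_1$ large, $K''K_1/K_1$ is separable and contains $g_1$ with $\tr g_1=1$ and $w(g_1)\geq-\epsilon$. Then $\sigma_1$ is also a symbol on $K''K_1$, and $\sigma=\Tr(h^{-1}g_1\sigma_1)$.
\end{proof}

\begin{lemma}\label{lem:finite}
Let $K/K_0$ be a finite extension of function fields and $w_0=w|_{K_0}$. For non-zero $\eta\in\omega_K$ and $\eta_0\in\omega_{K_0}$, put
\[
\delta=\inf\{-w(h):\Tr_{K^h/K_0^h}(h\eta)=\eta_0\}\in[-\infty,\infty).
\]
\begin{enumerate}
\item If $\uA_{\eta_0}(w_0)<\infty$, then $\uA_\eta(w)\leq\uA_{\eta_0}(w_0)+\delta$. In particular $\delta$ is finite.
\item If $\delta$ is finite, then $a_\eta(w)\geq a_{\eta_0}(w_0)+\delta$.
\item If $a_{\eta_0}(w_0)=\infty$, then $a_\eta(w)=\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take $h$ as in the definition of $\delta$, and replace it by $h'\in K$ using weak approximation. Then $\Tr_{K/K_0}(h'\eta)=c\eta_0$ with $w_0(c)=0$. Take a net of divisorial $v_i\to w_0$ with $A_{\eta_0}(v_i)\to\uA_{\eta_0}(w_0)$. By (F1) there are extensions $v_i'$ with
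\[
A_\eta(v'_i)+v'_i(h')\leq A_{\eta_0}(v_i)+v_i(c).
\]
For each $f\in K^\times$, the minimal polynomial of $f$ shows that $v'_i(f)$ is eventually bounded. So a subnet converges to an extension $w'$ of $w_0$, and $\uA_\eta(w')+w'(h')\leq\uA_{\eta_0}(w_0)$. If $h'$ has large enough values at the other extensions, this forces $w'=w$.

(b) By Lemma \ref{lem:lift}, $a_{\eta_0}(w_0)$ can be computed with expressions $\eta_0=\Tr(g\sigma)$ on fields $K'\supset K^h$. Write $\Tr_{K'/K^h}(g\sigma)=h\eta$. Then $-w(h)\geq\delta$ and $\eta=\Tr_{K'/K^h}(h^{-1}g\sigma)$.

(c) If $K/K_0$ is separable and $\eta=\eta_0$, then $\delta\geq0$ and (b) applies. So we may assume that $K\subset\tilde K:=K_0^{1/p}$. By the Frobenius isomorphism, $a=\infty$ for $\tilde K$ over the ground field $\tilde k=k^{1/p}$. Write $\tilde K=K_1\otimes_{k_1}\tilde k$ with $k_1/k$ and $K_1/K$ finite. Fix a non-zero $\lambda_1\colon k_1\to k$ that does not decrease orders, and $\theta\in\omega_{K_1/k_1}$ with $\Tr_{K_1/K}(\theta\otimes\lambda_1)\neq0$.

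Over $\tilde k$ we can write $\theta=\Tr(g\sigma)$ with $w(g)$ arbitrarily large. Each such expression is defined over a finite extension $k_2$ of $k_1$. Compose the functional in $\sigma$ with an extension of $\lambda_1$ to $k_2$ that does not decrease orders. This gives a symbol $\sigma'$ over $k$ with $\theta\otimes\lambda_1=\Tr(g\sigma')$. Taking the trace to $K^h$ proves (c).
\end{proof}

\begin{proposition}\label{prop:approx}
We have $\uA_\eta(w)\leq a_\eta(w)$. If the value group of $w$ is discrete and $a_\eta(w)<\infty$, then $w$ is divisorial and $A_\eta(w)\leq a_\eta(w)$.
\end{proposition}
\begin{proof}
Suppose first that $w$ is divisorial. Choose a transcendence basis $x_i$ such that $w$ is a Gauss valuation on $K_0=k(x_1,\dots,x_n)$, and let $\eta_0=\bigwedge\dlog x_i$. Then $a_{\eta_0}(w_0)\geq0=A_{\eta_0}(w_0)$, and $\delta\geq A_\eta(w)$ by (F1). So $A_\eta(w)\leq a_\eta(w)$.

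The other assertions hold for $K=k$, and by Lemma \ref{lem:finite} they pass to finite extensions. So it suffices to prove them for $K=F(x)$, assuming them for $y=w|_F$. Take $\eta=\eta_F\wedge dx$.

Extend $w$ to $\bar F(x)$ and let $\rho=\sup_{b\in\bar F}w(x-b)$. For $\gamma<\rho$, let $D_\gamma=\{b\in\bar F:w(x-b)\geq\gamma\}$. Let $w_\gamma$ be the Gauss valuation of weight $\gamma$ in $x-b$, for any $b\in D_\gamma$. We have $w_\gamma(x-b')=\min(\gamma,w(x-b'))$ for all $b'\in\bar F$. Hence $w_\gamma\leq w$ on polynomials, and $w_\gamma\to w$ as $\gamma\to\rho$.

Choose $b\in D_\gamma$ of minimal degree $d$ over $F^h$. By continuity of roots, we may assume that its minimal polynomial $P$ lies in $F[x]$. Let $Q\in F^h[x]$ run through the monic polynomials of degree $d-1$. They have no root in $D_\gamma$, so $w(Q(b))=w_\gamma(Q)\leq(d-1)\gamma$. Thus
\[
e_\gamma=w_\gamma(P)-\sup_Qw_\gamma(Q)
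\]
is finite. We claim that
\begin{equation}\label{eq:two}
a_\eta(w)\geq a_{\eta_F}(y)+e_\gamma,\qquad\uA_\eta(w_\gamma)\leq\uA_{\eta_F}(y)+e_\gamma .
\end{equation}

Let $\ell\colon F(b)\to F$ be the coefficient of $b^{d-1}$, and define $\eta_1\in\omega_{F(b)}$ by $\Tr(h\eta_1)=\ell(h)\eta_F$. Lemma \ref{lem:finite}(b) gives $a_{\eta_1}\geq a_{\eta_F}(y)-\sup_Qw_\gamma(Q)$. Suppose that $\eta_1=\Tr(g\sigma)$, with $\sigma$ a symbol on $F'\supset F^h(b)$. Since $\ell(1/(x-b))=1/P$, we get
\[
\Tr_{F'(x)/F^h(x)}\bigl(g\,\sigma\wedge\dlog(x-b)\bigr)=\eta/P .
\]
Over $K^h$, one of the local traces is therefore $h\eta/P$ with $w(h)\leq0$. So $a_\eta(w)\geq w(g)+w(P)\geq w(g)+w_\gamma(P)$. This gives the first inequality.

Let $w_0$ be the Gauss valuation of $F(P)$ with weight $w_\gamma(P)$. We check that $w_\gamma$ is its only extension to $K$. An extension to $\bar F(x)$ is the Gauss valuation of a disc. This disc contains a root of $P$, as otherwise $P-c$ would have larger value than $P$ for some $c\in\bar F$. After conjugating over $F^h$ we may assume that this root is $b$, and then the value of $P$ determines the radius.

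Euler's formula gives $\Tr_{K/F(P)}(Q\eta)=\eta_F\wedge dP$. Taking Gauss extensions of divisorial valuations close to $y$, we get $\uA_{\eta_F\wedge dP}(w_0)\leq\uA_{\eta_F}(y)+w_\gamma(P)$ from (F3). Now Lemma \ref{lem:finite}(a) gives the second inequality. By \eqref{eq:two} and semicontinuity, $\uA_\eta(w)\leq a_\eta(w)$.

Finally let $w$ be discrete with $a_\eta(w)<\infty$. By \eqref{eq:two}, $y$ is divisorial and $e_\gamma$ is bounded above. If $y$ is trivial, or if the residue field of $w$ is transcendental over that of $y$, then $w$ is divisorial. Otherwise the center of $w$ on $\mathbb P^1_{\sO_y}$ is a closed point, and remains so when we blow it up repeatedly. Let $\eta_i$ generate the canonical sheaf at the $i$-th center. The numbers $w(\eta/\eta_i)$ increase strictly, so they tend to $\infty$. For fixed $i$ and for $\gamma\in\bQ\,y(F^\times)$ close to $\rho$, the divisorial valuation $w_\gamma$ has the same $i$-th center as $w$. Hence
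\[
A_\eta(w_\gamma)\geq w_\gamma(\eta/\eta_i)\geq w(\eta/\eta_i)-1 .
\]
But (F1) for $K/F(P)$ gives $A_\eta(w_\gamma)\leq A_{\eta_F}(y)+e_\gamma$. This is a contradiction.
\end{proof}

\subsection{Valuations of effective rings}
The next result replaces Krull's principal ideal theorem.

\begin{proposition}\label{prop:krull}
Let $(\sA,\Omega)$ be effective and $0\neq s\in\sA$. If $V$ is a DVR, assume that $s$ divides a power of $\pi$. Assume that some valuation $u$ of $K$ is non-negative on $\sA$ and has $u(s)=1$.
\begin{enumerate}
\item There is a valuation $w$ of $K$, non-negative on $\sA$, with $w(s)=1$ and $\uA_\Omega(w)\leq1$.
\item If $\Omega/s^r$ is lc, then some localization $\sA_\fp$ is the local ring of a divisor, with uniformizer $s$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $M$ be the compact space of semivaluations $w\colon\sA\to[0,\infty]$ with $w(s)=1$. For $f\in\sA[1/s]$ put $\chi(f)=\min_{w\in M}w(f)$. Since $u\in M$, this is finite for $f\neq0$.

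If $\chi(f)>0$ then $f$ is integral over $\sA$. Indeed, otherwise some valuation ring of $K$, of arbitrary rank, contains $\sA$ but not $f$. Then $s$ lies in its maximal ideal, and measuring values against that of $s$ gives $w\in M$ with $w(f)\leq0$.

By Zorn's lemma there is a minimal closed subset $\Gamma\subset M$ on which all the minima $\chi(f)$ are attained. Let $w\in\Gamma$ and $\fq=w^{-1}(\infty)$. Call $\eta$ \emph{small} at $w$ if $\eta=\Tr(g\sigma)$ where, for some $N$ and some $H$ as in Lemma \ref{lem:symbol}, $g^N/H$ is a root of a monic polynomial whose other coefficients lie in $\sA_\fq$ and have positive value at $w$.

\begin{claim}\label{claim:peak}
Given finitely many forms $\eta_i$ that are small at $w$, a neighborhood $W$ of $w$ in $\Gamma$, and $\epsilon>0$, there are $c\in\sA[1/s]$ and $w'\in W$ with $c\eta_i\in T(\sA)$ and $0\leq w'(c)<\epsilon$.
\end{claim}
\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}
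Let $c_j$ be the coefficients in question, and $b\in\sA\setminus\fq$ a common denominator. Shrink $W$ to an open set on which the value of $b$ is bounded and the values of the $c_j$ are positive. By minimality of $\Gamma$, some non-zero $f\in\sA$ has value $>\chi(f)$ everywhere on the compact set $\Gamma\setminus W$.

For $m\gg0$, the element $f_1=f^mb$ attains its minimum on $\Gamma$ only inside $W$, and $\chi(f_1c_j)>\chi(f_1)$ for all $j$. By Dirichlet's theorem there are $l\geq1$ and $l'\in\bZ$ such that $c=f_1^ls^{-l'}$ satisfies $0\leq\chi(c)<\epsilon$. Then $\chi(c^ec_j)>0$ for all $e\geq1$. So each $(cg)^N/H$ is integral over $\sA$, and Lemma \ref{lem:symbol} applies. For $w'$ take a point of $\Gamma$ where $f_1$ is minimal.
\end{proof}

Since $c^r\eta^r/\Omega\in\sA$, shrinking $W$ and $\epsilon$ gives
\begin{equation}\label{eq:small}
\eta\text{ small at }w\text{ and }\eta^r/\Omega\in\sA_\fq\quad\Longrightarrow\quad w(\eta^r/\Omega)\geq0 .
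\end{equation}

We next find true valuations in $\Gamma$. Fix a finitely generated $B\subset\sA$ containing $s$, and a finite purely inseparable $k'/k$ such that $Kk'/k'$ is separable. Choose $0\neq h\in\pi sB$ such that:
\begin{itemize}
\item $B[1/h]$ is regular, and its canonical module has a generator $\eta$ with $\eta^r/\Omega$ a unit;
\item $B'=B[1/h]k'$ is smooth over $k'$, and $\Tr\colon\omega_{B'}\to\omega_{B[1/h]}$ is surjective.
\end{itemize}
These properties persist if we enlarge $k'$ by a purely inseparable extension. The open set $\Gamma'=\{w\in\Gamma:w(h)<\infty\}$ is not empty.

Suppose that $w\in\Gamma'$ has $\fq\neq0$. Let $\fq'\neq0$ be the prime of $B'$ over $\fq\cap B$, and enlarge $k'$ so that its residue field is separable over $k'$. There are $f_1,\dots,f_n\in B'$, integral over $B$, whose differentials are a basis at $\fq'$, and with $f_1\in\fq'$. Let $\sigma$ be a symbol built from them. Then $\eta=\Tr(gf_1\cdots f_n\sigma)$ for some $g\in B'_{\fq'}$. For every $m$,
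\[
(s^{-m}gf_1\cdots f_n)^2/(\pi f_1\cdots f_n)\in\fq'B'_{\fq'},
\]
and a power of this element lies in $\fq\sA_\fq$. So $s^{-m}\eta$ is small for every $m$, contradicting \eqref{eq:small}. Hence $\Gamma'$ consists of valuations of $K$.

Let $w\in\Gamma'$, and let now $\eta$ be any form with $a_\eta(w)>0$. By weak approximation, $\eta=\Tr_{K'/K}(g\sigma)$ with $K'/K$ finite and $g$ of positive value at all extensions of $w$. Taking $N$ large, we see that $\eta$ is small. Since $a_\eta(w)-a_\Omega(w)=w(\eta^r/\Omega)/r$, \eqref{eq:small} says that
\[
a_\eta(w)>0\quad\Longrightarrow\quad a_\eta(w)\geq a_\Omega(w),
\]
and also that $a_\Omega(w)<\infty$, as otherwise every form would be small. The numbers $a_\eta(w)$ form a coset of the value group of $w$, which contains $\bZ$. So $a_\Omega(w)\leq1$, and in case of equality both the value group and the coset equal $\bZ$. Proposition \ref{prop:approx} gives (a).

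If $\Omega/s^r$ is lc then $\uA_\Omega(w)\geq1$, so equality holds. By Proposition \ref{prop:approx}, every $w\in\Gamma'$ is $\ord_E$ for an lc place $E$ of $\Omega/s^r$, with uniformizer $s$. Fix one, and take a regular affine model on which $E=\{s=0\}$ is regular and $\Omega$ is a generator. The points of $\Gamma'$ near $w$ have values $>-1$ on the generators of this model. They are $\bZ$-valued, so they are centered on it. As $E$ is the only lc place over this model, $w$ is isolated in $\Gamma$.

Take $\eta$ with $a_\eta(w)=1$, and let $0\neq f\in\sO_w$. Claim \ref{claim:peak} gives $c$ with $w(c)=0$ and $c\eta,cf\eta\in T(\sA)$. Then $b=c^r\eta^r/\Omega$ and $bf$ lie in $\sA$, and $w(b)=0$. So $\sO_w$ is a localization of $\sA$.
\end{proof}

\section{Sources of log canonical centers}\label{sec:sources}

\begin{notation}
A \emph{chart} $(U,\Omega)$ is a normal affine model $U$ of a function field $K$, together with an lc $r$-form $\Omega$ that has no zeros on $U$. Thus $(U,-\frac1r\operatorname{div}\Omega)$ is an lc pair. By (F2), connected affine \'etale neighborhoods in a chart are charts. The \emph{closed fiber} is the fiber over $\kappa$.
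\end{notation}

\subsection{Linking two lc places}

\begin{theorem}\label{thm:link}
Let $E_0,E_1$ be lc places of a chart $(U,\Omega)$, with centers $Z_0,Z_1\subset U$. Let $x$ be a generic point of $Z_0\cap Z_1$ that lies in the closed fiber. Let $\tilde E_0,\tilde E_1$ be the Gauss extensions of $E_0,E_1$ to $K(s_0,s_1)$, with weights $(1,0)$ and $(0,1)$.

Then some model of $K(s_0,s_1)$ has a regular point of codimension two over $x$ at which $s_0,s_1$ are regular parameters, $\tilde E_i=\{s_i=0\}$, and the divisor of $\Omega\lf{s_0,s_1}$ is $-r(\tilde E_0+\tilde E_1)$. In particular, $x$ is an lc point.
\end{theorem}
\begin{proof}
Let $v_i=\ord_{E_i}$, and consider the normal domain
\[
\sB=\bigoplus_{a,b\in\bZ}\{f\in\sO_{U,x}:v_0(f)\geq a,\ v_1(f)\geq b\}\,s_0^{-a}s_1^{-b}.
\]
It is the intersection of $\sO_{U,x}[s_0^{\pm1},s_1^{\pm1}]$ with the local rings of the $\tilde E_i$, along which $\Omega\otimes(ds_0\wedge ds_1)^{\otimes r}$ has order zero. Since $s_0-s_1$ is a unit along both $\tilde E_i$, the ring $\sA=\sB/(s_0-s_1)$ embeds in $\sO_{U,x}[s^{\pm1}]$, where $s$ is the common image of the $s_i$. By Proposition \ref{prop:adjunction}, $(\sA,s^r\Omega\lf s)$ is effective.

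The ideals of $Z_0$ and $Z_1$ map into $s\sA$, hence so does a power of $\fm_x$. Each $v_i$ is bounded above on $\sO_{U,x}$ by a divisorial valuation centered at $x$: if $v_i$ is not centered at $x$, blow up, as in Lemma \ref{lem:residue}, a divisor of $k(E_i)$ centered at $x$. By (R4) a single valuation bounds $v_0+v_1$. Its Gauss extension with weight $1$ is non-negative on $\sA$. Finally $\Omega\lf s$ is lc. So Proposition \ref{prop:krull}(b) gives a prime $\fp\subset\sA$ over $x$ such that $\sA_\fp$ is the local ring of a divisor, with uniformizer $s$.

Let $\sO$ be the corresponding localization of $\sB$. Its maximal ideal is generated by the regular sequence $s_0-s_1,s_0$. So its completion $\hat\sO$ is regular of dimension two. Let $B\subset\sB$ be a normal finitely generated subalgebra that contains $\sO(U)$, $s_0$, $s_1$ and generates the residue field of $\sO$. Let $\sO'$ be its localization dominated by $\sO$. By the dimension formula $\dim\sO'=2$.

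The map $\hat\sO'\to\hat\sO$ is a surjection between two-dimensional domains, hence an isomorphism. If $a,b\in\sO'$ and $a/b\in\sO$, then $a\in b\hat\sO'\cap\sO'=b\sO'$. So $\sO=\sO'$ is the local ring of a regular point of a model. The center of $\tilde E_i$ on $\sB$ is $s_i\sB$, so $\tilde E_i=\{s_i=0\}$.

The form $\Omega\lf{s_0,s_1}$ has poles of order $r$ along the $\tilde E_i$, and no zeros on $\Spec\sO$. As it is lc, it has no other poles there. The blow-up of the closed point is an lc place. By (F3), its restriction to $K$ is an lc place centered at $x$.
\end{proof}

\subsection{Sources and adjunction}
Two pairs $(K_i,\Omega_i)$ are \emph{stably isomorphic} if they become isomorphic after each is replaced with some $(K_i(z_1,\dots,z_{a_i}),\Omega_i\lf{z_1,\dots,z_{a_i}})$.

\begin{definition}
Let $x$ be an lc point in the closed fiber of a chart. A \emph{source} at $x$ is an extension $S$ of $k(x)$ with an $r$-form $\Omega_S$, such that
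\begin{itemize}
\item $(S,\Omega_S)$ is stably isomorphic over $k(x)$ to the residue of an lc place centered at $x$, and
\item $\Omega_S$ has no lc place that is trivial on $k(x)$.
\end{itemize}
If $x$ is the generic point of $U$, its source is $(K,\Omega)$.
\end{definition}

\begin{proposition}\label{prop:source}
\leavevmode
\begin{enumerate}
\item Sources exist, and any two sources at $x$ are stably isomorphic over $k(x)$.
\item The separable closure $F^s$ of $k(x)$ in a source $S$ is Galois over $k(x)$. For $a\gg0$, every element of its Galois group extends to an automorphism of $(S(z_1,\dots,z_a),\Omega_S\lf z)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Take an lc place centered at $x$ whose residue has the form $(S(z_1,\dots,z_a),\Omega_S\lf z)$ with $k(x)\subset S$ and $a$ maximal. If $\Omega_S$ had an lc place trivial on $k(x)$, Lemma \ref{lem:residue} applied to its Gauss extension would increase $a$. So $S$ is a source.

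Let $S$ be any source. By (F3), an lc place of $\Omega_S\lf{z_1,\dots,z_b}$ that is trivial on $k(x)$ is trivial on $S$. So it is an lc place of $(\mathbb P^1_S)^b$ with its toric boundary, hence a toric divisor. Its residue is therefore stably isomorphic to $S$.

Now let two sources come from lc places $E_0,E_1$. The residue along $\tilde E_i$ is stably isomorphic to the residue along $E_i$. The point given by Theorem \ref{thm:link} defines an lc place of each $k(\tilde E_i)$, trivial on $k(x)$, and these two places have the same residue. This residue is stably isomorphic to both sources.

(b) Take an \'etale neighborhood $(U',x')$ of $x$ with $k(x')=F^s$. Every factor of $S\otimes_{k(x)}k(x')$ is a source at $x'$. In the diagonal factor, $k(x')$ has no proper separable algebraic extension. By (a) the same holds in all factors. So $F^s\otimes_{k(x)}F^s$ splits completely, and $F^s/k(x)$ is Galois. The factors are then copies of $S$ in which $k(x')$ is embedded through the elements of the Galois group. Applying (a) to them gives the automorphisms.
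\end{proof}

Let $D\subset U$ be a prime divisor that is an lc place. By Lemma \ref{lem:residue} and the effectivity of the different \cite[4.5]{Kol13}, $(D^n,\Omega_D)$ is a chart.

\begin{lemma}\label{lem:adj}
Let $x'\in D^n$ have image $x\in U$. Then $x'$ is an lc point if and only if $x$ is one. If they are lc points of the closed fiber, a source at $x'$ is a source at $x$.
\end{lemma}
\begin{proof}
If $x'$ is an lc point, Lemma \ref{lem:residue} shows that $x$ is one. It also gives the assertion on sources, since $k(x')/k(x)$ is finite.

Conversely let $x$ be an lc point. In characteristic zero we use (R6). Otherwise, replacing $V$ by $k$ if necessary, $x$ lies in the closed fiber. Passing to an \'etale neighborhood and to a component of the preimage of $D$, we may assume that $x'$ is the only point of $D^n$ over $x$. Apply Theorem \ref{thm:link} to $E_0=D$ and an lc place $E_1$ centered at $x$. We obtain an lc place of $\Omega_D\lf{z_1,z_2}$ over $x$. Its restriction to $k(D)$ is centered at $x'$, and has log discrepancy zero by (F3).
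\end{proof}

\subsection{Automorphisms of sources}

\begin{proposition}\label{prop:torsion}
Let $E$ be an lc place of a chart $(U,\Omega)$, centered at a point $x$ of the closed fiber. Let $S=k(E)$, and let $F$ be the algebraic closure of $k(x)$ in $S$. Assume that $F=F_0(z_1,\dots,z_j)$ is purely transcendental over a field $F_0\supset\kappa$, with $j\geq0$. Let $\Theta\in F^\times\Omega_E^m$ be an lc form, and $g$ an $F_0$-automorphism of $S$ such that
\[
gz_i=\lambda_iz_i,\qquad g\Theta=\mu\Theta,\qquad\lambda_i,\mu\in F_0^\times .
\]
Then $\mu$ is a root of unity.
\end{proposition}
\begin{proof}
We may assume that $m=1$. We will not use that $\Omega$ is lc, but only that it has no zeros on $U$, that $A_\Omega(\ord_E)=0$, and that $\Theta$ is lc.

\medskip\noindent\emph{Step 1: we may assume that $\kappa$ is finitely generated.}
The fields $k(x),F_0,F,S$, together with $z_i,g,\Omega_E,\Theta$, descend to every large enough finitely generated $\kappa_1\subset\kappa$. The descended $\Theta$ is lc. Indeed, a pole of order $>r$ on a regular model would survive extension of scalars, because the canonical sheaf of the normalization of a Gorenstein scheme is contained in the pullback of its canonical sheaf. The hypotheses on these data are preserved by a finitely generated purely transcendental extension $\kappa_2/\kappa_1$. So it suffices to realize them by a triple $(U,\Omega,E)$ over a ground ring with residue field such a $\kappa_2$. If $V$ is a field, we simply descend the triple.

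Otherwise write $V=C[[\pi]]/(\phi)$, with $C$ a Cohen ring and $\phi$ a regular parameter. By Popescu's theorem \cite[07GC]{Stacks} applied to $\bZ_{(p)}\to C[[\pi]]$, the ring $V$ is a filtered colimit of regular local rings $\Lambda$ essentially of finite type over $\bZ$. Let $U^\circ$ be the regular locus of $U$. Choose a regular affine model $Y\to U$ on which $E=\{e=0\}$ is regular, $e^r\Omega$ is a generator, and $Y\setminus E$ is open in $U^\circ$. With $n=\operatorname{trdeg}_kK$, the following data and properties descend to some $\Lambda$:
\begin{itemize}
\item $U$ is flat of relative dimension $n$, and $U^\circ$ and $Y$ are flat local complete intersections;
\item $U\setminus U^\circ$ is the union of a closed set with fibers of dimension $\leq n-2$ and a closed subset of $\{\pi=0\}$ with fibers of dimension $\leq n-1$;
\item $\Omega^{-1}$ is regular on $U^\circ$, and $e^r\Omega$ is a generator on $Y$;
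\item $Y\setminus E$ is open in $U^\circ$, and $E$ is a flat local complete intersection over $\Lambda/\pi$.
\end{itemize}
Let $\kappa_1$ be the residue field of $\Lambda$. Base-change to the completion $V'$ of the valuation ring of the $\fm_\Lambda$-adic order. Since $\pi\notin\fm_\Lambda^2$, it is a uniformizer of $V'$. The residue field $\kappa_2$ of $V'$ is purely transcendental over $\kappa_1$. The new $E$ is an integral Cartier divisor, so the new $Y$ is regular at its generic point. The residue along it is the descended $\Omega_E$, as adjunction commutes with these base changes. Normalize the component of the new $U$ over which $E$ lies. The complement of $U^\circ$ has codimension $\geq2$, so $\Omega$ has no zeros on this normalization. This is the required triple.

\medskip\noindent\emph{Step 2: an effective graded ring.}
Apply Proposition \ref{prop:adjunction}(a) to the extended Rees algebra
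\[
\bigoplus_{d\in\bZ}\{f\in\sO(U):\ord_Ef\geq d\}\,s^{-d},
\]
the form $\Omega\otimes(ds)^{\otimes r}$ and the element $s$. Let $e$ be a uniformizer of $E$ and $\xi$ the class of $e/s$. We find that $\operatorname{gr}_E\sO(U)\subset S[\xi]$ is effective for $\Omega_E\lf\xi$. Let $G$ be the $F$-algebra it generates. It is an integral extension of a localization, so $(G,\Theta\lf\xi)$ is effective.

Realize $E$ on a normal model projective over $U$, and let $E_x$ be the normalized generic fiber of $E\to\overline{\{x\}}$. It is projective over $F$. If $\ord_Ef\geq d$, the poles of $(f/e^d)|_{E_x}$ lie on a fixed finite set of divisors. Their orders are $O(d)$, as one sees by resolving the corresponding codimension two points of the model. So
\[
G\subset G'=\bigoplus_{d\geq0}H^0(E_x,dH)\,\xi^d
\]
for a very ample divisor $H$. Choose a Noether normalization $F[y]=F[y_1,\dots,y_l]\subset G'$ with the $y_i$ of degree one.

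\medskip\noindent\emph{Step 3: reduction to a lower bound.}
Suppose that $\mu$ is not a root of unity. Then it is transcendental over $\mathbb F_p$. So $F_0$ is the function field of a curve over a subfield $k_0$, and $\mu$ has a zero $\nu$ on this curve. By Riemann--Roch there is $t\in F_0$ whose only zero is $\nu$. Normalize $\nu$ by $\nu(t)=1$. From now on the ground field is $k_0$, and $\Theta$ is a form over $k_0$ by a choice of generator of $\omega_{F_0/k_0}$. We have $A_\Theta\geq0$ on the divisorial valuations that are trivial on $F_0$. We will find a constant $C$ such that
\begin{equation}\label{eq:bound}
A_\Theta(w_0)\geq-C\quad\text{for all divisorial $w_0$ on $S$ such that $w_0|_F$ is a Gauss extension of $\nu$.}
\end{equation}
This set of valuations is non-empty and stable under $g^{\pm1}$, while $A_\Theta(w_0\circ g^i)=A_\Theta(w_0)+i\,\nu(\mu)/r$. So \eqref{eq:bound} gives a contradiction as $i\to-\infty$.

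Let $O=k_0[t^{\pm1},z_1^{\pm1},\dots,z_j^{\pm1}]$, and let $G^\sharp$ be the normalization of $O[y]$ in $S(\xi)$. Then $G^\sharp\otimes_O\Frac O=G'$. Choose $0\neq q\in O$ such that $\Psi=q^{-r}\Theta\lf\xi$ has no zeros along those divisors of $\Spec G^\sharp$ that do not dominate $\Spec O$. The ring $G^\circ=G\cap G^\sharp$ is the intersection of $G$ with the local rings of these divisors. So $(G^\circ,\Psi)$ is effective. None of this depends on $w_0$.

\medskip\noindent\emph{Step 4: a comparison of valuations.}
Fix $w_0$ as in \eqref{eq:bound}, put $\alpha=(w_0(z_i))_i\in\bQ^j$, and take its Gauss extension to $S(\xi)$ with weight $0$. Let $\nu_0,\nu_\infty,\nu_\alpha$ be the monomial valuations of $k_0(t,z,y)$ that give $(t,z,y)$ the weights
\[
(1,\alpha,0),\qquad(-1,0,0),\qquad(0,\alpha,0).
\]
Their extensions to $S(\xi)$ are Gauss valuations in $\xi$. For $h\in S(\xi)$, let $\nu_*(h)$ be the minimum of the values of $h$ at the extensions of $\nu_*$. If $X^d+\sum c_iX^{d-i}$ is the minimal polynomial of $h$, then $\nu_*(h)=\min_i\nu_*(c_i)/i$. The inequality $\nu_0+\nu_\infty\leq\nu_\alpha$ is clear on $O[y]$, so it holds on $G^\sharp$.

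Let $O_0\subset k_0(t,z)$ be the valuation ring of $\nu_0$. By the choice of $t$, its normalization in $F$ is local. Since $F$ is algebraically closed in $S$, the normalization of $O_0[y]$ in $S(\xi)$ has a unique homogeneous maximal ideal. After adding a large multiple of the degree, $w_0$ and all extensions of $\nu_0$ are centered at this ideal. By (R4), $w_0(h)=O(d+1)$ for homogeneous $h\in G'$ of degree $d$ with $0\leq\nu_0(h)<1$. Multiplying by powers of $t$, and then taking powers of $h$, we get a constant $\beta$ with $w_0(h)\leq\nu_0(h)+\beta d$ for all homogeneous $h\in G'$.

Let $u$ be obtained from an extension of $\nu_\alpha$ by increasing the weight of $\xi$ by $\beta$. We have shown that
\begin{equation}\label{eq:dominate}
w_0+\nu_\infty\leq u\quad\text{on }G^\sharp .
\end{equation}

\medskip\noindent\emph{Step 5: proof of \eqref{eq:bound}.}
Let $C_1$ be the maximum of $A_\Psi$ on the extensions $w_\infty$ of $\nu_\infty$. It does not depend on $w_0$. Choose $N\geq1$ such that $Nw_0$ and the $Nw_\infty$ are $\bZ$-valued, and $b_0=NA_\Psi(w_0)$ and $b_1=NC_1$ are integers. Extend $Nw_0$ to $S(\xi,s_0,s_1)$ with weights $(1,0)$, and each $Nw_\infty$ with weights $(0,1)$. Let $\sB$ be the intersection of $G^\circ[s_0^{\pm1},s_1^{\pm1}]$ with the rings of these Gauss valuations. The form
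\[
(s_0^{1-b_0}s_1^{1-b_1})^r\,\Psi\lf{s_0,s_1}
\]
has log discrepancy $\leq1$ at each of them, so $\sB$ is effective for it. By Proposition \ref{prop:adjunction}(b), the ring $\sB/(s_0-s_1)\subset G^\circ[s^{\pm1}]$ is effective for
\[
\Psi'=(s^{1-b_0-b_1}/q)^r\,\Theta\lf{\xi,s}.
\]

The units $t(s_1/s_0)^N$ and $z_is_0^{-N\alpha_i}$ of $\sB$ map to $t$ and $z_i'=z_is^{-N\alpha_i}$. Let $\sA$ be the localization of $\sB/(s_0-s_1)$ at the non-zero elements of $k_0[t,z']$. It is an effective algebra over $k_1=k_0(t,z')$. The Gauss extension of $Nu$ with weight $1$ in $s$ is trivial on $k_1$, and by \eqref{eq:dominate} it is non-negative on $\sA$. So Proposition \ref{prop:krull}(a) gives a valuation $w$, trivial on $k_1$, with $w(s)=1$ and $\uA_{\Psi'}(w)\leq1$.

Valuations that are trivial on $k_1$ are trivial on $F_0$. Hence $\uA_{\Theta\lf{\xi,s}}(w)\geq0$, and therefore $b_0+b_1\geq-w(q)$. Write $q=\sum_Jq_J(t)z^J$ with $q_J\neq0$. Then
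\[
w(q)=N\min_J\alpha\cdot J,\qquad w_0(q)=\min_J(\nu(q_J)+\alpha\cdot J).
\]
Since $b_0=N(A_\Theta(w_0)-w_0(q))$, we conclude that
\[
A_\Theta(w_0)\geq w_0(q)-\min_J\alpha\cdot J-C_1\geq\min_J\nu(q_J)-C_1 .
\]
This proves \eqref{eq:bound}.
\end{proof}

\section{Gluing for stable pairs}

We now prove Theorem \ref{thm:main}. To lighten the notation, we drop the bars.

\begin{notation}
We let:
\begin{itemize}
\item $R$ be as in Theorem \ref{thm:main}, and $(X,D+\Delta)$ be an lc pair proper over $R$, with $K_X+D+\Delta$ ample and with a gluing datum $D^n\to E$;
\item $L=\omega_X^{[r]}(rD+r\Delta)$, where $r$ is even and such that $L$ is very ample;
\item $D'\subset D^n$ be the union of the components on which $\tau$ is defined, $n_1\colon D'\to X$ the natural map, and $n_2=n_1\circ\tau$;
\item $C=\Spec\bigoplus_mH^0(X,L^m)$ and $C'=\Spec\bigoplus_mH^0(D',n_1^*L^m)$.
\end{itemize}
\end{notation}

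Since $\tau$ preserves the different, it identifies $n_1^*L$ with $n_2^*L$. We obtain two finite morphisms $C'\rightrightarrows C$. A section of $L^m$ is \emph{invariant} if its two pullbacks agree. If $R=V$, a section of $L$ defines an lc form on each component of $X$ where it is non-zero, and its non-vanishing locus there is a chart over $V$ or $\kappa$.

\subsection{Finiteness of the relation}

\begin{lemma}\label{lem:chains}
Assume that $R=V$, and let $Z\subset X$ be an lc center. Consider the scheme of chains
\[
Z^n\times_XD'\times_XD'\times_X\dots\times_XD',
\]
where each $D'$ maps to the left by $n_1$ and to the right by $n_2$. Every generic point of this scheme maps to an lc point under each of the projections to $X$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:adj}, if one point of a chain is an lc point, then all of them are. By induction on the length, it suffices to prove the following. Let $W$ be normal and integral, and $W\to X$ a finite morphism whose image is an lc center. Then a generic point $\zeta$ of $W\times_XD'$ maps to an lc point $x$.

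Over a suitable \'etale neighborhood of $x$, we may replace $W$ and $D'$ by connected components, each with a single point over $x$ and a purely inseparable residue extension there. Then $\zeta$ is the only point of $W\times_XD'$ over $x$. So $x$ is a generic point of the intersection of the images of $W$ and $D'$, which are lc centers. We conclude by Theorem \ref{thm:link}, applied over $V$, $k$ or $\kappa$, or by (R6) in characteristic zero.
\end{proof}

\begin{proposition}\label{prop:finite}
The equivalence relation generated by $C'\rightrightarrows C$ is finite.
\end{proposition}
\begin{proof}
Let $R_m\subset C\times_RC$ be the closed set of pairs joined by a chain of at most $m$ steps. It is finite over $C$. The first projections of the sets $R_{m+1}\setminus R_m$ are constructible and decreasing. Their intersection is the set of points whose geometric equivalence class is infinite. If it is empty, compactness of the constructible topology gives $R_m=R_{m+1}$ for some $m$, and we are done.

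This intersection is $\mathbb G_m$-stable, and it misses the vertex, which is finite over $R$. So it is the preimage of a subset $N\subset X$ that is an intersection of constructible sets. We must show that $N=\emptyset$.

\medskip\noindent\emph{Reduction.}
We may base-change to the separable closure of $\Frac R$, and then to the completed strict henselizations of $R$. These base changes preserve log canonicity. For separable field extensions this follows from (F2), (F3) and a limit argument. For completions, note also that a vertical divisor is extracted by blow-ups of vertical centers, and these descend. A generic fiber of characteristic zero misses $N$ by (R6). Treating fields first, we may thus assume that $R=V$, that $\kappa$ is separably closed, and that $N$ lies in the closed fiber.

Suppose that $N\neq\emptyset$. It contains the generic points of its closure, so it has only finitely many points of maximal dimension. Let $\Sigma\subset X$ be the set of points equivalent to one of them. It is finite, because the relation preserves $N$ and dimensions.

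\medskip\noindent\emph{The points of $\Sigma$ are lc points.}
Let $x\in\Sigma$, and let $Z$ be a minimal lc center through $x$, with generic point $\zeta$. By Lemma \ref{lem:chains} and minimality, every chain starting at $x$ is a specialization of a chain starting at $\zeta$. The same holds in $C$, since away from the vertex the chains in $C$ form a $\mathbb G_m$-bundle over the chains in $X$. If $\zeta\neq x$ then $\zeta\notin N$, so the relation over $\zeta$ is contained in some $R_m$. Then the same is true over $x$, which is absurd.

\medskip\noindent\emph{A groupoid.}
For each $x$ in $\Sigma$ or in $n_1^{-1}(\Sigma)$, choose a source and adjoin many variables to it. Call the resulting field $S_x$. Residues identify $L\otimes S_x$ with $\omega_{S_x}^{\otimes r}$, independently of the section of $L$ that defines the chart. Let $Z_x$ be the normalization of $\overline{\{x\}}$ in $S_x$. It is projective over $\kappa$, and polarized by the pullback of $L$.

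Every non-zero section of $L^m$ on $Z_x$ gives an lc form on $S_x$. Indeed, near the center of a given valuation it is a regular function times a power of a section coming from $X$, and the latter gives an lc form by Lemma \ref{lem:residue}.

With enough variables, Proposition \ref{prop:source} and Lemma \ref{lem:adj} provide:
\begin{itemize}
\item isomorphisms $S_{n_i(x')}\cong S_{x'}$ for $x'\in n_1^{-1}(\Sigma)$ and $i=1,2$;
\item for $x\in\Sigma$, finitely many $k(x)$-automorphisms of $S_x$ that act transitively on the geometric fibers of $Z_x\to X$ over $x$.
\end{itemize}
All of them respect the identifications $L\otimes S_x=\omega_{S_x}^{\otimes r}$, and induce isomorphisms between the polarized varieties $(Z_x,L)$. Let $\mathcal G$ be the groupoid they generate.

We claim that $\mathcal G$ induces only finitely many isomorphisms between the $(Z_x,L)$. Its automorphism groups are finitely generated, and a finitely generated torsion linear group is finite \cite[(9.9)]{Lam}. So it suffices to show that an automorphism $g$ of $S_x$ in $\mathcal G$, with $x\in\Sigma$, has finite order on $\bigoplus_mH^0(Z_x,L^m)$.

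After replacing $g$ with a power, it is diagonalizable over $\kappa$, and its eigenvalues generate a torsion-free group. The field $F=k(Z_x)$ is generated by eigenvectors. Choose eigenvectors $z_1,\dots,z_j\in F$ whose eigenvalues are a basis of the group generated by the eigenvalues of those generators. Then $F=F_0(z_1,\dots,z_j)$ with $F_0=F^g$. The $z_i$ are algebraically independent over $F_0$, since their monomials have distinct eigenvalues.

The field $S_x$ is the residue field of an lc place: take an lc place centered at $x$ in a chart $U$, and its Gauss extension with weights $1$ over $U\times\mathbb A^c$. So Proposition \ref{prop:torsion} applies to every eigenvector in $H^0(Z_x,L^m)$. All eigenvalues are roots of unity, hence equal to $1$. This proves the claim.

A geometric point of $C$ over $x\in\Sigma$ lifts to the $\mathbb G_m$-bundle of $L$ on $Z_x$, and its lifts lie in one $\mathcal G$-orbit. If two such points are the images of a point of $C'$ over $x'$, lifting that point to $Z_{x'}$ shows that their orbits coincide. So each equivalence class over $\Sigma$ is contained in the image of a finite orbit. This contradicts $\Sigma\subset N$.
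\end{proof}

\subsection{Existence of the quotient}

\begin{proposition}\label{prop:quotient}
The invariant sections of the powers of $L$ have no common zero. There are a demi-normal scheme $Y$, proper over $R$, and a finite morphism $q\colon X\to Y$ with
\begin{equation}\label{eq:quotient}
\sO_Y=\{f\in q_*\sO_X: f|_{D^n}\text{ comes from }E\}.
\end{equation}
The morphism $q$ is the normalization, its conductor is $D$, and it induces the given gluing datum.
\end{proposition}
\begin{proof}
If $\Frac R$ has characteristic zero, (R6) gives a finite invariant morphism from $C_\bQ$ to the cone over the glued generic fiber. So the geometric quotient of $C_\bQ$ exists \cite[Lemma 9.10]{Kol13}. By Proposition \ref{prop:finite} and (R5), the geometric quotient of $C$ exists in all cases. It is affine by Chevalley's theorem. Therefore $\sO(C)$ is finite over the graded ring $A$ of invariant sections. This gives the first assertion, and $A$ is of finite type over $R$ by the Artin--Tate lemma.

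The structure sheaf of $Y_1=\Proj A$ consists of the functions on $X$ whose restriction to $D'$ is $\tau$-invariant. Imposing the condition \eqref{eq:quotient} on the inseparable components defines a subsheaf of $\sO_{Y_1}$ that contains all squares. It is the structure sheaf of a scheme $Y$ with the same underlying space, again of finite type by Artin--Tate. The morphism $q$ is finite and birational, so $Y$ is proper with normalization $X$.

The condition in \eqref{eq:quotient} can be tested at the generic points of $D$. Since $X$ is $S_2$, so is $Y$. Away from $q(D)$, the morphism $q$ is an isomorphism. At a generic point $y$ of $q(D)$, the ring $(q_*\sO_X)_y$ is semi-local and regular of dimension one. Its quotient by the radical is a reduced algebra of degree two over $k(y)$, and $\sO_{Y,y}$ is the preimage of $k(y)$. So $y$ is a node with the prescribed conductor; see \cite[1.41]{Kol13} and \cite[\S3]{Pos24}.
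\end{proof}

\subsection{Descent of the log canonical sheaf}

\begin{proposition}\label{prop:descent}
Let $\Delta_Y=q_*\Delta$. Then $K_Y+\Delta_Y$ is $\bQ$-Cartier and ample, and $(Y,\Delta_Y)$ is slc.
\end{proposition}
\begin{proof}
Let $a$ be an invariant section of $L^m$. At a node $y$, the sheaf $\omega_Y$ has a generator $\gamma$. It pulls back to a generator of $\omega_X(D)$, and if the node is separable its residue is $\tau$-anti-invariant \cite[5.7, 5.8]{Kol13}, \cite[\S3.2]{Pos24}. Write $a=f\gamma^{rm}$ with $f\in(q_*\sO_X)_y$. In the separable case $f|_{D'}$ is invariant, because $r$ is even. So $f^2\in\sO_{Y,y}$ in both cases.

Thus $a^2$ is a section of the $S_2$ sheaf $\omega_Y^{[2rm]}(2rm\Delta_Y)$. On the open set $\{a\neq0\}$ of $Y$ it generates this sheaf in codimension one, hence everywhere. By Proposition \ref{prop:quotient} these open sets cover $Y$, so $K_Y+\Delta_Y$ is $\bQ$-Cartier. Its pullback under the finite surjection $q$ is $K_X+D+\Delta$, which gives the other assertions.
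\end{proof}

\subsection{Proof of the gluing theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The normalization of a pair on the left-hand side is an lc pair with ample log canonical divisor. The morphism between the normalized conductors has degree two, and its covering involution preserves the different \cite[\S2.3]{Pos21}, \cite[\S\S2--3]{Pos24}. So the map is well defined.

A demi-normal scheme is recovered from its normalization and gluing datum by \eqref{eq:quotient}, since this formula holds at the nodes and both sides are $S_2$; see \cite[Proposition 5.3]{Kol13}. So the map is injective. It is surjective by Propositions \ref{prop:quotient} and \ref{prop:descent}.
\end{proof}

\end{document}
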